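\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\nrm}[1]{\lVert #1\rVert}
\newcommand{\sa}{\mathsf a}
\renewcommand{\sb}{\mathsf b}
\newcommand{\cc}{\mathsf c}
\newcommand{\st}{\mathsf t}

\title{Characterizing the Groups Presented by\\ Weight-Reducing Rewriting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which groups are presented by finite convergent weight-reducing string rewriting systems. They are exactly the finitely generated virtually free groups without a subgroup $\Z\times\Z/p$, for $p$ prime. We also solve the corresponding problem for length-reducing systems up to a free factor: a group $G$ satisfies this condition if and only if $G*F_r$ has a finite convergent length-reducing presentation for some free group $F_r$.

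Thus the two necessary conditions found in the 1980s are sufficient in the first setting, and sufficient up to a free factor in the second. In both settings the conjectured answer, the class of plain groups, is too small. The proof labels words with elements of finite subgroups, and builds weights under which a change of label propagates only to a bounded depth.
\end{abstract}

\section{Introduction}

A finite convergent string rewriting system solves the word problem of the monoid it presents. Suppose that every rule decreases length or, more generally, the sum of positive weights assigned to the letters. Then the solution takes linear time, and the normal forms are the unique cheapest words. An algebraic description of the groups with such a presentation has been sought since the 1980s.

Two restrictions were found early, for length-reducing systems. The group must be virtually free~\cite{Die87}, and its elements of infinite order must have cyclic centralizers~\cite{MO88}. The known examples were the \emph{plain} groups, the free products of finitely many finite groups and copies of $\Z$. Madlener and Otto~\cite{MO87} conjectured that there are no others. The question whether the plain, the length-reducing and the weight-reducing groups all coincide is recorded in~\cite[Section~3.3]{DDM}.

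To see what is at stake, recall that an element of a virtually free group is a product of syllables from finite groups. This product is unique only up to moving elements of the edge groups across the junctions between syllables. We think of the choice made at a junction as a label. The textbook normal form fixes the labels by pushing a `carry' towards one end of the word, and the carry may travel arbitrarily far. In $\Z\times\Z/2=\langle\st\rangle\times\langle\cc\rangle$ this cannot be avoided, and the rule $\st\cc\to\cc\st$ that moves the carry does not decrease any weight. The situation is different in
\[
  G_0=\langle \sa,\sb,\cc \mid \sa^2,\ \sb^2,\ \cc^2,\ (\sa\cc)^3,\ (\sb\cc)^3\rangle\cong S_3*_{\Z/2}S_3 .
\]
This group is presented by the convergent system
\begin{equation}\tag{$R_0$}
  \sa\sa\to\varepsilon\qquad \sb\sb\to\varepsilon\qquad \cc\cc\to\varepsilon\qquad
  \sa\cc\sa\to\cc\sa\cc\qquad \sb\cc\sb\to\cc\sb\cc
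\end{equation}
which reduces weight if $\sa$ and $\sb$ weigh $2$ and $\cc$ weighs $1$. Here a carry $\cc$ stops at the next letter.

The contribution of this paper is that carries can be made to stop in every virtually free group in which no centralizer forbids it. We say that a group has \emph{finite centralizers} if each non-trivial element of finite order has a finite centralizer.

\begin{theorem}\label{thm:main}
For a group $G$ the following are equivalent:
\begin{enumerate}[\rm(i)]
\item $G$ is finitely generated, virtually free, and has finite centralizers;
\item $G$ is presented by a finite convergent weight-reducing system;
\item for some $r$, the group $G*F_r$ is presented by a finite convergent length-reducing system.
\end{enumerate}
\end{theorem}

Our approach comes from work of Endrullis and Hendriks~\cite{EH10} on a different subject, termination of outermost term rewriting. They observe that a semantic labeling need not be invariant under rewriting. It is enough that a change of label dies out within contexts of bounded depth (their \emph{C-models}), for then finitely many rules, extended with contexts, keep the labels correct. In Section~\ref{sec:codes} we formulate this bounded-depth condition for the cheapest words of a group. In Section~\ref{sec:construct} we show that it yields a finite set of rules.

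The difficulty is to realize the condition by weights. Finite centralizers do imply that a label can be read off from a bounded part of the word. However, a weight belongs to a single letter, and a letter is just a group element. It does not see its neighbours, and a letter made cheap for one purpose can be used for any other. We overcome this in Section~\ref{sec:extend} by an induction on the number of labels available at a junction. Section~\ref{sec:length} turns weights into lengths.

\subsection*{Related work.}
Every finitely generated virtually free group has a finite convergent system, see~\cite[Example~1.5]{DW}. It also has a finite length-reducing system whose irreducible words are the geodesics~\cite{GHHR}. The issue is to have uniqueness and a decreasing weight together.

Previous results on this issue show that restricted systems present only plain groups. This holds for left-hand sides of length two~\cite{AMO86}, for right-hand sides of length at most one~\cite{EiP19}, and for inverse-closed alphabets with left-hand sides of length at most three~\cite{EP22}. Inverse-closed systems correspond to geodetic Cayley graphs~\cite{EGPST}, and their geometry is studied in~\cite{EP21}. Carvalho~\cite{Car26} recently gave a non-plain virtually free group with a Cayley graph that is $2$-geodetic but not geodetic. For a recent list of open problems, including the conjecture of Madlener and Otto, see~\cite{Kfo26}.

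Besides~\cite{EH10}, we borrow three ideas. Bounding the number of rewrite steps by the loss of weight (Lemma~\ref{lem:base}) is the standard argument for context-freeness, compare~\cite{Die87}. Singling out one letter and treating the blocks it delimits as a new alphabet, over a smaller algebraic structure, follows the pattern of the local divisor induction in~\cite{DKRW}. Splitting a letter of weight $n$ into $n$ letters is a familiar device. We analyse it using sorts, in the spirit of type elimination~\cite{Zan94}.

\section{Preliminaries}\label{sec:prelim}

We refer to~\cite{BO93} for string rewriting and to~\cite{Ser80} for groups acting on trees. A finite system $R$ over a finite alphabet $\Sigma$ is \emph{weight-reducing} if there is an additive extension $w$ of a map $\Sigma\to\N\setminus\{0\}$ with $w(\ell)>w(r)$ for all rules $\ell\to r$. It is \emph{length-reducing} if all letters can be given weight $1$. It is \emph{convergent} if it is terminating and confluent. It \emph{presents} $G$ if the monoid $\Sigma^*/{\leftrightarrow_R^*}$ is isomorphic to $G$. The alphabet need not be closed under inverses. We write $\bar u$ for the value in $G$ of a word $u$.

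We use two published results.

\begin{theorem}[\cite{Die87}, {\cite[Corollary~2.4]{MO88}}]\label{thm:necessary}
A group presented by a finite convergent length-reducing system is virtually free, and each of its elements of infinite order has an infinite cyclic centralizer.
\end{theorem}

\begin{theorem}[\cite{KPS73}]\label{thm:kps}
A finitely generated group is virtually free if and only if it is the fundamental group of a finite connected graph of finite groups.
\end{theorem}

Every infinite subgroup of a virtually free group has an element of infinite order. So a virtually free group has finite centralizers if and only if it has no subgroup $\Z\times\Z/p$ with $p$ prime.

\begin{lemma}\label{lem:finite}
Let $G$ have finite centralizers and let $H\le G$ be finite. Only finitely many $g\in G$ satisfy $H\cap gHg^{-1}\ne1$. In particular, the normalizer of $H$ is finite if $H\neq1$.
\end{lemma}
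\begin{proof}
For $h,h'\in H\setminus\{1\}$, the set of solutions of $gh'g^{-1}=h$ is empty or a coset of the centralizer of $h'$.
\end{proof}

In Sections~\ref{sec:codes} and~\ref{sec:extend} we fix a group $G$ with finite centralizers, an action of $G$ on a tree, and a vertex $o$ with stabilizer $A$. The tree need not be locally finite. Put $\nrm g=d(o,go)$. This function is subadditive, and multiplication by elements of $A$ on either side does not change it.

\begin{definition}
A product $g_1\cdots g_n$ is \emph{straight} if $\nrm{g_1\cdots g_n}=\nrm{g_1}+\dots+\nrm{g_n}$. A \emph{class} is a subset of $G$ that contains $1$ and is closed under straight products.
\end{definition}

A factor of a straight product is straight. A straight product remains straight when a factor is replaced by a straight product of the same value. We use both facts without mention. All products in $A$ are straight, and $A$ is a class.

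\section{Generalizing Normal Forms to Merging Codes}\label{sec:codes}

During the construction we allow several cheapest words for one element, and we allow weights with priorities. Tuples of natural numbers are added componentwise and compared lexicographically. This order is a well-order compatible with addition.

\begin{definition}
A \emph{code} for a class $L$ consists of a finite set $\Sigma\subseteq L\setminus\{1\}$ of letters and a map $w:\Sigma\to\N^d\setminus\{0\}$, for some $d$, such that each $z\in L$ is the value of a straight word over $\Sigma$. The least weight of such a word is denoted by $|z|$. The straight words that attain it are \emph{optimal}. The \emph{points} of a word are the values of its prefixes.
\end{definition}

Factors of optimal words are optimal. Replacing such a factor by another optimal word of the same value gives an optimal word. In an optimal word, the prefix that reaches the point $p$ has weight $|p|$. These weights increase strictly along the word, so its points are distinct.

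\begin{definition}\label{def:merging}
Let $F\subseteq L$ be finite. An \emph{$F$-lane} of $z\in L$ is a triple $(a,u,a')$ such that $a,a'\in F$, the word $u$ is optimal, and $a\,u\,a'$ is a straight product with value $z$. Its \emph{points} are the elements $ap$ with $p$ a point of $u$. A code is called:
\begin{enumerate}[(i)]
\item \emph{merging} if for every finite $F\subseteq L$ and all but finitely many $z\in L$, some point lies on all $F$-lanes of $z$;
\item \emph{definite} if each $z\in L$ has exactly one optimal word $[z]$, and for every finite $F\subseteq L$ there is a $D\in\N$ with the following property. If $[z]=\alpha m\beta$, where $\alpha$ and $\beta$ have $D$ letters each and $m$ is non-empty, then every $F$-lane $(a,u,a')$ of $z$ has $u=\alpha'm\beta'$ with $a\bar\alpha'=\bar\alpha$.
\end{enumerate}
\end{definition}

Definiteness is our counterpart of the C-model condition of~\cite{EH10}: a bounded change at the ends affects the optimal word only to depth $D$. A definite code is merging, since $\bar\alpha$ lies on all $F$-lanes of $z$ as soon as $[z]$ has more than $2D$ letters.

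\begin{example}
Let $A=\Z\times\Z/2$, with letters $\st,\st^{-1},\cc$ of weight $1$. The lanes $(\cc,\st^n,1)$ and $(1,\st^n,\cc)$ of $\cc\st^n$ are disjoint for every $n$. So this code is not merging. In contrast, the next lemma applies to $G_0$ and $R_0$.
\end{example}

\begin{lemma}\label{lem:base}
If the group $A$ is presented by a finite convergent weight-reducing system, then the class $A$ has a definite code.
\end{lemma}
\begin{proof}
The irreducible letters represent distinct non-trivial elements. With their weights they form a code whose optimal words are the irreducible words. Let $\lambda\geq1$ bound the lengths of both sides of the rules, and let $(a,u,a')$ be an $F$-lane of $z$. We have $w(u)\le|a^{-1}|+|z|+|a'^{-1}|$. Hence a reduction of $[a]\,u\,[a']$ to $[z]$ loses weight at most $|a|+|a^{-1}|+|a'|+|a'^{-1}|$. So it has at most $c$ steps, where $c$ depends only on $F$.

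Write the current word as $\alpha m\beta$, starting with $m=u$. The word $m$ is irreducible. So, while $m$ has more than $\lambda$ letters, a redex lies within $\alpha$ followed by the first $\lambda$ letters of $m$, or within the last $\lambda$ letters of $m$ followed by $\beta$. Move these letters into $\alpha$ or $\beta$, and rewrite there. If $u$ has more than $(c+1)\lambda$ letters, we end with $[z]=\alpha m\beta$, where $\alpha$ and $\beta$ have bounded length and $m$ is a factor of $u$ that starts at the point $\bar\alpha$ of the lane. Otherwise $[z]$ has bounded length.
\end{proof}

The following lemma allows us to ignore ties between words, provided that lanes merge.

\begin{lemma}\label{lem:definite}
A class with a merging code has a definite code.
\end{lemma}
\begin{proof}
We first obtain uniqueness. Call $z\neq1$ \emph{prime} if $1$ and $z$ are the only points common to all optimal words for $z$. There are finitely many primes. Indeed, if $z\notin\Sigma\cup\{1\}$, each optimal word for $z$ has the form $sus'$ with $s,s'\in\Sigma$ and gives a $\Sigma$-lane $(s,u,s')$. A common point of these lanes shows that $z$ is not prime.

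Take the primes as new letters, and give $z$ the weight $(|z|,1)$. For $y\in L$, let $1=p_0,\dots,p_k=y$ be the points common to all old optimal words for $y$, ordered by weight. The elements $p_{i-1}^{-1}p_i$ are prime and form a straight word $[y]$ of weight $(|y|,k)$.

Any straight word of primes with value $y$ has first weight component at least $|y|$. Suppose equality holds. Then substituting arbitrary old optimal words for its letters gives an old optimal word, which reaches $p_i$ at weight $|p_i|$. This cannot happen strictly inside a letter, because that letter would not be prime. So every $p_i$ is a point of the word of primes. Hence $[y]$ is the only new optimal word for $y$.

The new code is merging. If $(a,[y],a')$ is a new $F$-lane of $z$, then $(a,u,a')$ is an old one for every old optimal word $u$ for $y$. So a point common to all old $F$-lanes of $z$ is one of the $ap_i$.

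We now work in the new code. Enlarge $F$ to contain $1$ and all letters. Choose a finite $E\supseteq F$ such that the $F$-lanes of each $z\notin E$ have a common point. Let $(a,u,a')$ be an $F$-lane of $z\notin E$. It meets $(1,[z],1)$. Let $p$ be the first point of $[z]$ on the lane, and write $[z]=\alpha\gamma$ and $u=u_1u_2$ with $\bar\alpha=a\bar u_1=p$. If $\alpha$ or $u_1$ is empty, then $p\in F$. Otherwise, splitting off their last letters gives two disjoint $F$-lanes of $p$. In both cases $p\in E$.

Next let $q$ be the last point of $\gamma$ that is a point of $u_2$. Write $\gamma=m\beta$ and $u_2=m'u_3$ with $\bar m=\bar m'=q$. The symmetric argument gives $\bar\beta\in E$, and uniqueness gives $m=m'$. Therefore we can take for $D$ the maximal length of $[e]$ for $e\in E$.
\end{proof}

We will also need to dispose of letters that fix $o$.

\begin{lemma}\label{lem:positive}
Let $K$ be a class with a merging code, and suppose that $H=K\cap A$ is a finite group. Then the class $K^+=(K\setminus H)\cup\{1\}$ has a merging code.
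\end{lemma}
\begin{proof}
By Lemma~\ref{lem:definite} we may start from a definite code. An optimal word has fewer than $|H|$ consecutive letters from $H$, since its points are distinct. As new letters take the finitely many $z$ for which $[z]$ has exactly one letter outside $H$. Give $z$ the weight $(|z|,1)$ if $[z]$ begins with a letter from $H$, and $(|z|,0)$ otherwise.

Let $y\in K\setminus H$. The new straight words for $y$ with first component $|y|$ are the ways to cut $[y]$ into such factors. The only optimal one cuts immediately before each letter outside $H$, except the first such letter.

Now fix $F$ and the corresponding $D$. For all but finitely many $z$, the factor $m$ of Definition~\ref{def:merging}(ii) has at least two letters outside $H$. The point just before the second of them lies on all new $F$-lanes of $z$.
\end{proof}

\section{Extending Codes}\label{sec:extend}

We now enlarge a class by one element $\theta$, across which the elements of a finite group $H$ can be carried.

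\begin{definition}\label{def:extension}
Let $L'\subseteq L$ be classes, let $\theta\in L$ with $\nrm\theta>0$, and let $H$ be a finite group such that $H$ and $\theta^{-1}H\theta$ are contained in $A\cap L'$. We call $L$ an \emph{extension of $L'$ by $\theta$ over $H$} if the following hold.
\begin{enumerate}[(E1)]
\item Each $z\in L$ has a \emph{decomposition}, that is, it is a straight product $x_0\,\theta x_1\cdots\theta x_n$ with all $x_i\in L'$.
\item The number $n$ and the cosets $p_iH$, where $p_i=x_0\,\theta x_1\cdots\theta x_{i-1}$ for $1\le i\le n$, depend only on $z$.
\end{enumerate}
We put $p_{n+1}=z$ and call the $x_i$ \emph{gaps}. A \emph{block} is a straight product $\theta x$ with $x\in L'$. The $i$-th block of the decomposition is $\theta x_i=p_i^{-1}p_{i+1}$.
\end{definition}

The choice of $p_i$ within its coset is the label at the $i$-th junction. If $b$ is a block, then so is every element of $HbH$.

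Our goal is Theorem~\ref{thm:extend}, which says that if $L'$ has a merging code then so has $L$. Its proof is by induction on $|H|$. For the rest of this section we fix an extension as above and a merging code $(\Sigma',w')$ for $L'$. We assume the theorem for all extensions over groups of smaller order.

A block $b$ is \emph{short} if $b\in H\theta H$ or $H\cap bHb^{-1}\neq1$. The set $S$ of short blocks is finite by Lemma~\ref{lem:finite}, and $HSH=S$. Let $K^+$ be the class of straight products of short blocks, including the empty product.

\begin{lemma}\label{lem:short}
The class $K^+$ has a merging code.
\end{lemma}
\begin{proof}
If $H=1$, then $S=\{\theta\}$ and we take the single letter $\theta$. When the elements of $F$ are powers of $\theta$ with exponent at most $k$, all $F$-lanes of $\theta^n$ with $n\ge2k$ pass through $\theta^k$.

Let $H\neq1$. Let $S_0$ consist of the short blocks that normalize $H$, and let $Hb_1H,\dots,Hb_mH$ be the distinct double cosets in $S\setminus S_0$. Let $K_j$ be the class consisting of $H$ and the straight products of blocks from $S_0\cup Hb_1H\cup\dots\cup Hb_jH$. The class $K_0$ lies in the normalizer of $H$, so it is finite. Its non-trivial elements, with weight $1$, form a code that is trivially merging.

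We claim that $K_j$ is an extension of $K_{j-1}$ by $b=b_j$ over $H_j=H\cap bHb^{-1}$. The groups $H_j$ and $b^{-1}H_jb$ lie in $H\subseteq A\cap K_{j-1}$, and (E1) is clear. For (E2), consider a straight product $z=y_0\,by_1\cdots by_k$ with $y_l\in K_{j-1}$. Write each $y_l$ as an element of $H$ or as a product of short blocks outside $HbH$. Absorbing the elements of $H$ gives a decomposition of $z$ in $L$, with points $p_1,\dots,p_{n+1}$ as in Definition~\ref{def:extension}.

The displayed occurrences of $b$ correspond to the indices $i$ with $p_i^{-1}p_{i+1}\in HbH$. By (E2) for $L$, these indices depend only on $z$. The point $q$ before such an occurrence satisfies $q\in p_iH$ and $qb\in p_{i+1}H$. These two conditions determine $qH_j$, which proves the claim.

Since $b_j$ does not normalize $H$, we have $|H_j|<|H|$. By the induction hypothesis, $K_1,\dots,K_m$ have merging codes. As $K_m=H\cup K^+$ and $K_m\cap A=H$, Lemma~\ref{lem:positive} applies.
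\end{proof}

Lemma~\ref{lem:short} will deal with runs of short blocks. The letters it provides can also be used to begin a block that is not short, and we have to control this use. We will arrange that each such block forces a point of its own, whatever its neighbours are.

\begin{definition}
A \emph{spelling} of a block $b$ is a pair $(e,v)$ of a block $e$, the \emph{head}, and a word $v$ over $\Sigma'$, such that $e\,v$ is straight and $e\bar v\in bH$. Its \emph{points} are the elements $ep$ with $p$ a point of $v$. It is \emph{exact} if $e\bar v=b$, and \emph{basic} if $e\in S$. We put
\[
 f(b)=\min\{w'(v)\mid (e,v)\text{ is an exact basic spelling of }b\},
 \qquad f^*(b)=\min_{h\in H}f(bh).
\]
A basic spelling $(e,v)$ of $b$ is \emph{cheapest} if $w'(v)=f^*(b)$. A block is \emph{medium} if it is not short and its cheapest basic spellings have no common point. The set of medium blocks is denoted by $M$.
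\end{definition}

Every block has an exact basic spelling with head $\theta$, so $f$ is well defined. We have $f(hb)=f(b)$ for $h\in H$, and $f(b)=0$ if and only if $b\in S$. In a cheapest basic spelling $(e,v)$ the word $v$ is optimal, and the prefix of $v$ that reaches a point $\kappa$ of the spelling has weight $f(\kappa)$. Otherwise an exchange would give a cheaper spelling.

\begin{lemma}
The set $M$ is finite, and $HMH=M$.
\end{lemma}
\begin{proof}
For $h,h'\in H$, the cheapest basic spellings of $hbh'$ are the pairs $(he,v)$ with $(e,v)$ a cheapest basic spelling of $b$. Hence $HMH=M$. If $(e,v)$ is a cheapest basic spelling of $b=\theta x$, with $e\bar v=bh$, then $(\theta^{-1}e,v,h^{-1})$ is an $F_0$-lane of $x$ in $L'$, where $F_0=\theta^{-1}S\cup H$. These lanes have a common point for all but finitely many $x$.
\end{proof}

Choose $N\in\N$ and a map $\rho:S\cup M\to\{0,\dots,N\}$ such that $\rho=N$ on $S$, $\rho<N$ on $M$, and for $e,e'\in M$:
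\[
 \rho(e)=\rho(e')\iff He=He',\qquad\qquad f(e)>f(e')\implies\rho(e)<\rho(e').
\]
This is possible because $f$ is constant on each coset $He$. The \emph{cost} of a spelling $(e,v)$ with $e\in S\cup M$ is
\[
  \bigl(f(e)+w'(v),\ \rho(e)\bigr).
\]
Among these spellings of $b$, those of least cost are called \emph{best}. The cost does not change if $e$ is replaced by $he$ with $h\in H$.

We can \emph{expand} a spelling $(e,v)$ to a basic spelling $(s,v_0v)$, where $(s,v_0)$ is an exact basic spelling of $e$ with $w'(v_0)=f(e)$. It follows that the first component of the least cost is $f^*(b)$, and that every expansion of a best spelling is a cheapest basic spelling.

\begin{lemma}\label{lem:best}
If the block $b$ is not short, then its best spellings have a common point.
\end{lemma}
\begin{proof}
The heads of the best spellings have the same value under $\rho$. So either they all lie in $S$, or they all lie in one coset $He\subseteq M$. In both cases they have the same value $\varphi$ under $f$.

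Suppose that $b\in M$. For some $h\in H$, the spelling $(bh,\varepsilon)$ has a medium head with $f(bh)=f^*(b)$. By the choice of $\rho$ we get $\varphi=f^*(b)$. So each best spelling has an empty word and a head in $bH$. If $e$ and $he$ are two such heads, then $h\in H\cap bHb^{-1}=1$. Hence there is only one best spelling.

Suppose that $b\notin M$, and let $\kappa$ be a point of all cheapest basic spellings of $b$. Every expansion of a best spelling reaches $\kappa$ at weight $f(\kappa)$. If $f(\kappa)\geq\varphi$, this happens at or after the end of the head, so $\kappa$ is a point of all best spellings.

It remains to treat $f(\kappa)<\varphi$. Then the heads are medium. Let $e$ and $he$ be two of them, with $h\in H$. Expand $e$ by $(s,v_0)$, and $he$ by $(hs,v_0)$. Both expansions reach $\kappa$ after the prefix $v_1$ of $v_0$ of weight $f(\kappa)$. Thus $s\bar v_1=\kappa=hs\bar v_1$, and $h=1$. So all best spellings have the same head, which is a common point.
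\end{proof}

\begin{definition}\label{def:newcode}
Let $(\Sigma'',w'')$ be the code for $K^+$ from Lemma~\ref{lem:short}. For $s\in\Sigma''$ let $n(s)$ be its number of blocks. The \emph{extended code} has the alphabet $\Sigma=\Sigma'\cup M\cup\Sigma''$ and the weights
\[
 w(s)=\begin{cases}
 (w'(s),\ 0,\ 0)&\text{if }s\in\Sigma',\\
 (f(s),\ \rho(s),\ 0)&\text{if }s\in M,\\
 (0,\ n(s)N,\ w''(s))&\text{if }s\in\Sigma''.
 \end{cases}
\]
\end{definition}

By (E2), $n(s)$ is well defined and the three sets are disjoint. Consider a straight word over $\Sigma$, and write each of its letters from $\Sigma''$ as a straight product of short blocks. The word then reads
\begin{equation}\label{eq:read}
 v_0\ e_1v_1\ \cdots\ e_nv_n\qquad\text{with }e_i\in S\cup M\text{ and }v_i\in\Sigma'^*.
\end{equation}
This gives a decomposition of its value, with blocks $e_i\bar v_i$. The first two components of its weight are $(w'(v_0),0)$ plus the sum of the costs of the spellings $(e_i,v_i)$.

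Conversely, every straight product of the form~\eqref{eq:read} yields a straight word with these first two components, by writing each short head over $\Sigma''$. In particular, Definition~\ref{def:newcode} defines a code for $L$.

\begin{lemma}\label{lem:local}
If an optimal word of the extended code reads as~\eqref{eq:read}, then each $v_i$ is optimal in the code for $L'$, and for $1\le i<n$ the pair $(e_i,v_i)$ is a best spelling of $e_i\bar v_i$.
\end{lemma}
\begin{proof}
The first claim is clear. If the second fails for $i$, replace $(e_i,v_i)$ by a best spelling, whose value is $e_i\bar v_ih$ for some $h\in H$. Replace $e_{i+1}$ by $h^{-1}e_{i+1}$. The product keeps its value and remains straight. The $i$-th cost decreases and all others stay the same, contradicting optimality.
\end{proof}

\begin{theorem}\label{thm:extend}
If $L$ is an extension of $L'$ and $L'$ has a merging code, then $L$ has a merging code.
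\end{theorem}
\begin{proof}
We show that the extended code is merging. Let $F\subseteq L$ be finite. Fix a decomposition of each element of $F$, and let $k$ bound their numbers of blocks. For $z\in L$ fix a decomposition $x_0\,\theta x_1\cdots\theta x_n$ with points $p_i$. Call an index $j$ \emph{inner} if $k<j<n-k$.

Let $(a,u,a')$ be an $F$-lane of $z$. The decompositions of $a$ and $a'$, together with the reading~\eqref{eq:read} of $u$, concatenate to a second decomposition of $z$. By (E2), its $j$-th junction lies in $p_jH$. If $j$ is inner, its $j$-th block is a block of $u$ other than the last, so Lemma~\ref{lem:local} applies to it. In each of three cases we find a point that lies on the lane and does not depend on it.

\emph{Case 1: a gap is large.} Let $X\subseteq L'$ consist of $1$, the gaps of the elements of $F$, and the elements $\theta^{-1}e$ for $e\in S\cup M$. Put $F'=(\theta^{-1}H\theta)XH$, a finite subset of $L'$. Choose a finite $E'\supseteq F'F'$ outside which the $F'$-lanes in $L'$ have a common point. Suppose that $x_j\notin E'$.

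Each gap of the second decomposition lies in $X$, or is a straight product $x\,v_i\,x'$ with $x,x'\in X$. The gap $x_j$ differs from the $j$-th of these by a factor from $\theta^{-1}H\theta$ on the left and one from $H$ on the right. Hence some $v_i$ is the word of an $F'$-lane of $x_j$, and it is non-empty because $x_j\notin F'F'$. The points of this $F'$-lane, multiplied on the left by $p_j\theta$ (by $1$ if $j=0$), are points of $(a,u,a')$. So the common point of the $F'$-lanes of $x_j$ gives the required point.

\emph{Case 2: for some inner $j$, the block $b=\theta x_j$ is not short.} The lane spells a block $h^{-1}bh'$, starting from $p_jh$, in a best way. The head of this spelling is medium or its word is non-empty. In either case the head ends where a letter of $u$ ends, so all points of the spelling give points of the lane. The best spellings of $h^{-1}bh'$ are the translates by $h^{-1}$ of those of $b$. Thus the lane passes through $p_j\kappa$, where $\kappa$ is a common point for $b$ from Lemma~\ref{lem:best}.

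\emph{Case 3: there are $\ell$ consecutive inner indices $j,\dots,j+\ell-1$ with short blocks.} Here $\ell$ is chosen as follows. Let $k''$ be the maximum of $n(s)$ for $s\in\Sigma''$, and let $F''$ be the set of straight products of at most $k''$ short blocks. Take $\ell>2k''$ so large that the $F''$-lanes of every $z''\in K^+$ with $\nrm{z''}\ge\ell$ have a common point.

A best spelling of a short block has a short head and an empty word. So the $\ell$ blocks are covered by consecutive letters of $u$ from $\Sigma''$. Let $u''$ be the factor of $u$ strictly between the letters that contain the first and the last of these blocks. Replacing $u''$ by another straight word over $\Sigma''$ of the same value does not change the first two components of the weight. Hence $u''$ is optimal in the code for $K^+$. It is therefore the word of an $F''$-lane of $z''=p_j^{-1}p_{j+\ell}$, whose points, multiplied by $p_j$, lie on $(a,u,a')$. Since $\nrm{z''}\geq\ell$, we again obtain the required point.

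If none of the cases applies, then $n\le2k+\ell$ and all gaps lie in $E'$. This holds for only finitely many $z$.
\end{proof}

\section{Constructing Weight-Reducing Systems}\label{sec:construct}

We first pass from codes to rules. Call a word \emph{critical} if it is not optimal but all its proper factors are. A word that is not straight counts as not optimal. As in the context extension of~\cite{EH10}, the bound on the depth of a change ensures that finitely many left-hand sides suffice.

\begin{lemma}\label{lem:rules}
In the setting of Section~\ref{sec:prelim}, suppose that edge stabilizers are finite and that the class $G$ has a merging code. Then $G$ is presented by a finite convergent weight-reducing system.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:definite} we may assume that the code $(\Sigma,w)$ is definite. We show that there are finitely many critical words. It suffices to consider those of the form $u=sms'$ with $s,s'\in\Sigma$. Since $m=[\bar m]$, it is enough to show that $\bar m$ ranges over a finite set.

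Suppose that $u$ is straight, with value $z\neq1$. Then its points are distinct, as a repetition would give a proper factor that is not optimal. Let $F=\Sigma\cup\{1\}$, and suppose that the three $F$-lanes $(1,sm,s')$, $(s,ms',1)$ and $(1,[z],1)$ of $z$ have a common point. This point cuts $u$ into two proper factors, which are optimal. It cuts $[z]$ into two optimal factors with the same values. So $u=[z]$, a contradiction. Hence $z$, and with it $\bar m$, lies in a finite set.

Suppose that $u$ is not straight. The products $s\bar m$ and $\bar ms'$ are straight. Consider the path in the tree that joins $o$, $so$, $s\bar mo$ and $s\bar ms'o$ by geodesics. If $\bar mo\ne o$, this path has no backtracking, and $u$ would be straight. So $\bar m\in A$, and $\bar m$ maps the first edge of $[o,s'o]$ to the first edge of $[o,s^{-1}o]$. Edge stabilizers are finite, so there are finitely many such $\bar m$.

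Let $R$ consist of the rules $u\to[\bar u]$ with $u$ critical. Each rule strictly decreases the weight given on letters by $(\nrm s,w(s))$. Read these tuples as digits in a sufficiently large base. The result is a positive integer weight that preserves the finitely many strict inequalities. So $R$ is weight-reducing. Its irreducible words are the optimal words, one for each element of $G$, and its rules hold in $G$. Hence $R$ is convergent and presents $G$.
\end{proof}

\begin{theorem}\label{thm:weight}
Every finitely generated virtually free group $G$ with finite centralizers is presented by a finite convergent weight-reducing system.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:kps}, $G$ is the fundamental group of a finite connected graph of finite groups. We use induction on the number of edges. If there is none, then $G$ is finite and its multiplication table is a suitable system.

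Otherwise, remove an edge that does not disconnect the graph or, if the graph is a tree, remove a leaf with its edge. Then $G$ is an HNN extension of a group $A$ over a finite group, or an amalgam $A*_CB$ with $B$ finite. The induction hypothesis applies to $A$. Let $G$ act on the Bass--Serre tree of this splitting, and let $o$ be the vertex with stabilizer $A$. Edge stabilizers are finite. By Lemma~\ref{lem:base} the class $A$ has a merging code.

A \emph{step} is a directed geodesic between two distinct vertices of the orbit $Go$ with no interior vertex in $Go$. A step is a single edge in the HNN case. In the amalgam case it consists of two edges meeting at a vertex of finite degree. So there are finitely many orbits of steps, represented by $[o,\theta_1o],\dots,[o,\theta_mo]$, say. Every geodesic $[o,zo]$ is uniquely a concatenation of steps. Let $L_j$ be the set of those $z$ for which all these steps lie in the first $j$ orbits. Each $L_j$ is a class, $L_0=A$ and $L_m=G$.

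The stabilizer $H=A\cap\theta_jA\theta_j^{-1}$ of $[o,\theta_jo]$ is finite, and $L_j$ is an extension of $L_{j-1}$ by $\theta_j$ over $H$. Indeed, a decomposition of $z\in L_j$ amounts to choosing, for each $i$, an element $p_i$ that maps $[o,\theta_jo]$ to the $i$-th step of $[o,zo]$ in the $j$-th orbit. Such an element exists and is unique up to right multiplication by $H$.

By Theorem~\ref{thm:extend}, applied $m$ times, the class $G$ has a merging code. Lemma~\ref{lem:rules} completes the proof.
\end{proof}

\section{Transforming Weights into Lengths}\label{sec:length}

Let $R$ be a finite convergent system over $\Sigma$ that presents a group $G$ and reduces the weight $w$. For $g\in G$ let $[g]$ be its irreducible word.

\begin{definition}\label{def:split}
For each $s\in\Sigma$ take new letters $s_1,\dots,s_{w(s)}$. Put $\hat s=s_1\cdots s_{w(s)}$ and extend this map to words. The system $\hat R$ has the rules
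\begin{align}
 \hat\ell&\to\hat r &&\text{for }\ell\to r\text{ in }R,\label{eq:old}\\
 s_{i+1}\cdots s_{w(s)}\ \widehat{[s^{-1}]}\ s_1\cdots s_i&\to\varepsilon
   &&\text{for }s\in\Sigma\text{ and }1\le i<w(s).\label{eq:new}
\end{align}
\end{definition}

\begin{theorem}\label{thm:length}
The system $\hat R$ is finite, convergent and length-reducing. It presents $G*F_r$, where $r=\sum_{s\in\Sigma}(w(s)-1)$.
\end{theorem}
\begin{proof}
Finiteness and length reduction are immediate. For confluence we introduce the sorts $0$ and $(s,i)$ for $1\le i<w(s)$, with the convention $(s,0)=(s,w(s))=0$. The letter $s_i$ leads from sort $(s,i-1)$ to sort $(s,i)$. A word is \emph{well-sorted} if it is a path in the resulting graph of sorts. Let $\pi$ be the morphism to $G$ that maps $s_{w(s)}$ to $s$ and the other letters to $1$. Rewriting takes a path from $\sigma$ to $\tau$ to a path from $\sigma$ to $\tau$, and it preserves $\pi$.

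We claim that for all $\sigma$, $\tau$ and $g\in G$ there is at most one irreducible path $u$ from $\sigma$ to $\tau$ with $\pi(u)=g$. Suppose first that $u$ visits the sort $0$. Then $u=\alpha\hat v\beta$, where $\alpha$ is the shortest path from $\sigma$ to $0$ and $\beta$ is the shortest path from $0$ to $\tau$. The word $v$ is $R$-irreducible, so $v=[\pi(\alpha)^{-1}g]$, and $u$ is determined.

If $u$ does not visit $0$, then $\sigma=(s,i)$ and $\tau=(s,j)$ with $1\le i\le j<w(s)$, and $u=s_{i+1}\cdots s_j$ and $g=1$. For these data the only candidate of the first kind has $v=[s^{-1}]$. It begins with a left-hand side of~\eqref{eq:new}, so it is reducible. This proves the claim.

All left-hand sides are well-sorted, and hence so is every word formed by two overlapping left-hand sides. By the claim, the two reducts of such a word have the same normal form. So all critical pairs are joinable, and $\hat R$ is convergent.

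In the presented monoid every $\hat s$ is invertible, by~\eqref{eq:old}. A proper prefix $s_1\cdots s_i$ has the right inverse $s_{i+1}\cdots s_{w(s)}\widehat{[s^{-1}]}$, which is also a left inverse by~\eqref{eq:new}. So all letters are invertible and the monoid is a group. In a group the relations~\eqref{eq:new} follow from~\eqref{eq:old} by conjugation. Finally, replace each generator $s_{w(s)}$ by $\hat s$. The relations~\eqref{eq:old} become those of $G$, and the remaining $r$ generators occur in no relation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:weight} shows that (i) implies (ii), and Theorem~\ref{thm:length} that (ii) implies (iii). Assume (iii). By Theorem~\ref{thm:necessary}, $G*F_r$ is virtually free and has no subgroup $\Z\times\Z/p$. Its subgroup $G$ inherits both properties, and $G$ is finitely generated because it is also a quotient of $G*F_r$.
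\end{proof}

Condition (i) passes to finitely generated subgroups, which gives the following.

\begin{corollary}\label{cor:subgroups}
The groups with a finite convergent weight-reducing presentation are closed under taking finitely generated subgroups. They are exactly the finitely generated subgroups of the groups with a finite convergent length-reducing presentation.
\end{corollary}

\begin{example}
For the system $R_0$ of the introduction, Definition~\ref{def:split} gives $\cc\cc\to\varepsilon$ and
\begin{align*}
 \sa_1\sa_2\sa_1\sa_2&\to\varepsilon & \sa_2\sa_1\sa_2\sa_1&\to\varepsilon & \sa_1\sa_2\cc\,\sa_1\sa_2&\to\cc\,\sa_1\sa_2\cc\\
 \sb_1\sb_2\sb_1\sb_2&\to\varepsilon & \sb_2\sb_1\sb_2\sb_1&\to\varepsilon & \sb_1\sb_2\cc\,\sb_1\sb_2&\to\cc\,\sb_1\sb_2\cc
\end{align*}
This system presents $G_0*F_2$. A plain group acts on a tree with trivial edge stabilizers and finite vertex stabilizers, so each non-trivial finite subgroup fixes exactly one vertex. Two finite subgroups that meet non-trivially therefore generate a finite group. But $\langle\sa,\cc\rangle$ and $\langle\sb,\cc\rangle$ share $\cc$ and generate the infinite group $G_0$. So neither $G_0$ nor $G_0*F_2$ is plain, and the conjecture of~\cite{MO87} fails.
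\end{example}

\section{Discussion}

For weight-reducing systems the characterization is complete. For length-reducing systems it is complete up to a free factor, and we have not determined when that factor can be omitted. By Theorem~\ref{thm:main} and Corollary~\ref{cor:subgroups}, the two kinds of system present the same groups if and only if a length-reducing presentation of $G*F_r$ always implies one of $G$. This is what remains of the question in~\cite{DDM}.

Our construction depends on the direction in which words are read. A letter and its inverse may have different weights, and the alphabets of Section~\ref{sec:length} are in general not closed under inverses. The results therefore do not decide which groups have inverse-closed length-reducing presentations or, equivalently~\cite{EGPST}, geodetic Cayley graphs.

Finally, we have made no attempt to keep the systems small. Each level of the induction in Section~\ref{sec:extend} can add letters and weight components, and the weights determine the rank $r$ in Theorem~\ref{thm:length}. It would be interesting to bound the least possible $r$ in terms of the graph of groups.

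\end{document}
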